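# The stable homology of spaces of Heegaard splittings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, as the genus tends to infinity, the space of based Heegaard surfaces in a closed oriented 3-manifold $N$ has the integral homology of the space of based degree zero maps $N\to S^3$. In particular, the stable Goeritz group of the 3-sphere has the homology of $\Omega^3_0S^3$ and is rationally acyclic. The proof carries Galatius's scanning method into ambient dimension three.

## 1. Introduction

Let $N$ be a closed connected oriented smooth 3-manifold and $K_0\subset N$ a coordinate ball. Let $\mathcal H_g(N)$ be the space of genus $g$ Heegaard surfaces that meet $K_0$ in its equatorial disc, with the $C^\infty$ topology. Adding a trivial handle next to $K_0$ gives a map $t:\mathcal H_g(N)\to\mathcal H_{g+1}(N)$. Write $\mathrm{Map}^0_*(N,S^3)$ for the space of based maps of degree zero.

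**Theorem A.** *Scanning induces an isomorphism*
$$\operatorname*{colim}_g H_*(\mathcal H_g(N);\mathbb Z)\;\cong\;H_*(\mathrm{Map}^0_*(N,S^3);\mathbb Z).$$

Let $G_g$ be the group of isotopy classes of diffeomorphisms of $S^3$ that fix $K_0$ pointwise and preserve the standard genus $g$ Heegaard surface. This is the based *Goeritz group*. It is the intersection of the two handlebody subgroups in the mapping class group of a genus $g$ surface with one boundary circle. Put $G_\infty=\operatorname{colim}G_g$.

**Corollary B.** *We have $H_*(G_\infty;\mathbb Z)\cong H_*(\Omega_0^3S^3;\mathbb Z)$. Thus $H_n(G_\infty)$ is finite for every $n>0$, and $H_1\cong H_2\cong\mathbb Z/2$. For each prime $p$, the first $p$-torsion is a $\mathbb Z/p$ in degree $2p-3$.*

**Corollary C.** *The Poincaré series of $\operatorname{colim}_gH_*(\mathcal H_g(N);\mathbb Q)$ is $(1-x)^{-b_1(N)}$.*

### Previous results

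In degree zero, Theorem A is the Reidemeister–Singer theorem. Johnson and McCullough [JM] expressed the homotopy groups of spaces of Heegaard splittings in terms of $\mathrm{Diff}(N)$ and the Goeritz groups.

For $S^3$, the genus two Goeritz group has a known finite presentation [Ak, Cho]. Powell's conjectured generating set was confirmed in genus three by Freedman and Scharlemann [FS], and stably by Scharlemann [Sch]. A 2026 preprint of Iguchi [Ig] gives a proof in every genus. These results in large genus concern generators, so they bear only on $H_1$. To my knowledge, the stable homology was not known in any degree $\ge2$, for any $N$, even rationally.

For surfaces in simply connected manifolds of dimension at least five, Cantero and Randal-Williams [CRW] proved the analogue of Theorem A, extending the Madsen–Weiss theorem [MW]. Their theorem does not cover dimension three, where tubes can knot. They also obtain a stable range. Theorem A computes the colimit, and I do not prove a stable range.

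### Method

Galatius [Ga] computes the stable homology of $\mathrm{Aut}(F_n)$ by placing its classifying space inside a microflexible sheaf of graphs and scanning that sheaf. He restores the required global connectivity by attaching edges that run upward from local maxima.

We scan a sheaf of surfaces with nodes (§4). We then restore the Heegaard condition by drilling gradient lines that run upward from local maxima (§5). Enlarging a sufficient collection of such lines never destroys the Heegaard condition, and this replaces general position. Finally we remove the nodes by a nilpotence argument (§§6–7).

The delooping in §4 follows [Ga] and Kupers [Ku]. The use of the discriminant in §7 is inspired by Vassiliev [Va].

## 2. Quoted results

We use standard differential topology, Schottky uniformisation, and the following results.

**(Q1)** (Gromov; [EM, Theorem 7.2.4].) Consider an open, diffeomorphism-invariant differential relation on a natural bundle over $V$. Let $B\subset V$ be closed, and suppose every component of $V\setminus B$ has an exit to infinity. Then solutions prescribed near $B$ include into formal solutions prescribed near $B$ by a weak equivalence.

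**(Q2)** (Raptis [Ra].) A fibrewise map from a Serre microfibration to a Serre fibration is a weak equivalence if it is so on every fibre.

**(Q3)** (Segal [Se, A.1]; see also [Ga, §3].) Let $Z_\bullet$ be a semi-simplicial set and $Y_\bullet\subset Y\times Z_\bullet$ an open semi-simplicial subspace. If the fibres of $|Y_\bullet|\to Y$ are contractible, this map is a weak equivalence.

**(Q4)** ([Wa, §§2, 4].) Let $S$ be a compact connected oriented surface of genus $g$, with two marked intervals in $\partial S$. Consider isotopy classes of systems of disjoint arcs from one interval to the other that have connected complement and the same left-to-right order at both ends. They form a $(g-2)$-connected complex. The space of representatives of each class is contractible [Gr].

**(Q5)** (Gordon [Go].) Let $c_1,\dots,c_n$ be disjoint simple curves on the boundary of a handlebody. Suppose that attaching 2-handles along any subset of them gives a handlebody. Then for each $i$ there is a properly embedded disc that crosses $c_i$ once and misses the other $c_j$.

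**(Q6)** (Hainaut–Petersen [HP]; see [PW, §3.2].) Let $W$ be a handlebody of genus at least two, and let $\varepsilon>0$ be small. In the Teichmüller space of $\partial W$, let $\mathcal T_\varepsilon$ be the locus where the closed geodesics shorter than $\varepsilon$ bound discs that cut $W$ into balls. Then $\mathcal T_\varepsilon$ is contractible.

**(Q7)** ([Ha, Gr].) The group of diffeomorphisms of a handlebody fixing the boundary is contractible. The components of the diffeomorphism group are contractible for a closed surface of genus at least two, and for a compact surface relative to nonempty boundary.

**(Q8)** A compact orientable 3-manifold homotopy equivalent to a graph is a disjoint union of handlebodies. This follows from [He, Chapter 5] and the Poincaré conjecture.

All families are continuous in the $C^\infty$ topology. For an open relation, prescribing solutions near a domain or to infinite order along its frontier gives weakly equivalent spaces, by a cut-off argument. We use the two conventions interchangeably.

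## 3. Spaces and operations

A *node* of $f:N\to\mathbb R$ is a critical point on $f^{-1}(0)$ with nondegenerate indefinite Hessian. Call $f$ *nodal* if all its singular zeros are nodes. A *resolution* of a nodal $f$ is a function
$$f'=f+\sum a_i\beta_i,$$
where $\beta_i$ is a bump function equal to $1$ near the $i$th node and the $a_i$ are small and nonzero. The isotopy class of its zero set depends only on the signs of the $a_i$. Call $f$ *Heegaard* if, for every resolution, both $\{f'\ge0\}$ and $\{f'\le0\}$ are handlebodies.

A *marking* $m$ consists of disjoint balls $K_0,\dots,K_k$, each the unit ball of an oriented chart, and a model function $q$ on $K=\bigcup K_i$. On each ball, either $q=z$ (a *flat* ball) or $q=\pm(x^2+y^2-z^2)$ (a *conical* ball). The ball $K_0$ is always flat. Define:

- $\mathcal H(m)$, the space of Heegaard functions equal to $q$ on $K$ with no nodes outside $K$;
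- $\mathcal F(m)$, the space of sections $(f,\xi)$ of $\mathbb R\oplus T^*N$ equal to $(q,dq)$ on $K$ with no zeros outside $K$.

The *scanning map* is the inclusion $\mathcal H(m)\subset\mathcal F(m)$ given by $f\mapsto(f,df)$. The defining functions of a given surface form a convex set, and $N$ is parallelisable. So for $k=0$,
$$\mathcal H(m)\simeq\coprod_g\mathcal H_g(N),\qquad \mathcal F(m)\simeq\mathrm{Map}_*(N,S^3).$$

Let $\mathcal G$ be the set of bilinear forms $A=A_{\rm sym}+A_{\rm skew}$ on $\mathbb R^3$ such that $A_{\rm sym}$ is indefinite and $A_{\rm sym}+\tau A_{\rm skew}$ is invertible for all $\tau\in[0,1]$. It is open and $GL_3$-invariant, and it deformation retracts to its symmetric elements.

For a marking with only flat balls, called a *flat marking*, define:

- $\mathcal Z(m)$, the space of nodal functions equal to $q$ on $K$;
- $\mathcal Z^H(m)\subset\mathcal Z(m)$, the open subspace of Heegaard functions;
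- $\mathcal Y(m)$, the space of sections $(f,\xi)$ equal to $(q,dq)$ on $K$ with $D\xi\in\mathcal G$ at every zero of $(f,\xi)$.

Thus $\mathcal H\subset\mathcal Z^H\subset\mathcal Z\subset\mathcal Y$ and $\mathcal H\subset\mathcal F\subset\mathcal Y$.

Shrinking the balls does not change the weak homotopy type of these spaces, or of their subspaces defined by the number of zeros. An inverse is given by pulling back along a radial isotopy and multiplying by a positive function. We identify homology groups under shrinking.

### Tubes

Let $\alpha$ be an arc with interior in $\{f>0\}$ and with endpoints on the regular part of $f^{-1}(0)$, where it is transverse. It has a neighbourhood $D^2\times[-2,2]$, with coordinates $(y,z)$, in which $f=\lambda(y,z)(1-z^2)$ and $\lambda>0$.

Choose a radial bump function $\beta(y)$ whose only critical point in $\{\beta>0\}$ is a nondegenerate maximum $\beta(0)=1$. Choose a bump function $\chi(z)$ equal to $1$ near $[-1,1]$. The *tube of weight* $w\in[0,1]$ along $\alpha$ replaces $f$ by
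$$\lambda(y,z)\bigl(1-z^2-2w\beta(y)\chi(z)\bigr).\tag{1}$$
For $w<1/2$ the zero set changes by an isotopy. At $w=1/2$ it acquires exactly one node. For $w>1/2$ a neighbourhood of $\alpha$ has been transferred to the negative side. Tubes along arcs in $\{f\le0\}$ are defined symmetrically.

### Local operations

Replace $q$ inside one ball $K_i$ by a function that agrees with $q$ near $\partial K_i$, is a model function on a smaller ball, and has no singular zeros outside that smaller ball. This gives a map to the spaces for the new marking. The following such *local operations* preserve the Heegaard condition.

- $t_i$ adds a small trivial handle in $K_i$, away from its centre. In a conical ball we put it on the upper nappe. Small trivial tubes on the two sides of the surface give isotopic handles. Put $t=t_0$.
- $s^\pm$, for a flat ball $K_i$ with $i>0$, adds a tube of weight $1/2$ along a small trivial arc on the $\pm$ side. It marks a conical ball at the new node in place of $K_i$.

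Operations in different balls commute. They also commute with the map $\iota_j$ that forgets another flat ball $K_j$.

**Lemma 3.1.** *Every local operation is a weak equivalence on $\mathcal F$. For a flat marking, $\pi_0\mathcal F(m)\cong\mathbb Z$, the map $t$ shifts components by one, and $t_i\simeq t$ on $\mathcal F(m)$.*

*Proof.* A local operation glues a fixed nonvanishing section onto a collar of a boundary sphere of $N\setminus\operatorname{int}K$, so it is an equivalence.

For a flat marking, trivialise $TN$ and regard sections as maps to the group $S^3$ prescribed on $K$. Components are classified by the degree. Up to sign, this is the signed number of points with $\xi=0$ and $f<0$. For $\xi=df$ that number is $\chi(\{f\le0\})$, by Poincaré–Hopf.

Hence $t_i$ is pointwise multiplication by a map supported in a small ball, whose degree is $\pm1$ and is independent of $i$. These maps are homotopic relative to the shrunken balls, because their complement is connected. ∎

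Put
$$C_n(m)=H_n(\mathcal F(m),\mathcal H(m))[t^{-1}].$$
By Lemma 3.1, Theorem A is the case $k=0$ of the following statement.

**Theorem 3.2.** *$C_n(m)=0$ for all $n$ and all markings $m$.*

## 4. Scanning nodal surfaces

**Proposition 4.1.** *For a flat marking, $\mathcal Z(m)\to\mathcal Y(m)$ is a weak equivalence.*

Both spaces are solution spaces of open invariant relations. Up to contractible factors, the fibre of either relation is
$$\{(a,\xi,A):(a,\xi)\neq0\ \text{ or }\ A\in\mathcal G\},$$
with $A$ symmetric in the case of $\mathcal Z$. The inclusion of fibres is an equivalence on each of the two displayed open sets and on their intersection. So the spaces of formal solutions are equivalent. It suffices to prove the h-principle relative to $K$ for each relation.

Let $D=[-1,1]^2$, with coordinates $(y,z)$. A *slab* is a solution on some $[a,b]\times D$ that agrees with $(z,dz)$ to infinite order along $[a,b]\times\partial D$. An *end* is the infinite jet of a slab along a slice $\{x\}\times D$.

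**Lemma 4.2.** *For either relation, the space of slabs on $[a,b]\times D$ with two prescribed ends is nonempty and path connected.*

*Proof.* Any smooth extension of the boundary jet is a solution near the boundary. A generic extension has no singular zeros in the interior, so it is a slab. Two slabs can be deformed so that they agree near the boundary and have no interior singular zeros.

For $\mathcal Y$, they then differ by an element of $\pi_3(\mathbb R^4\setminus0)=\mathbb Z$. In a small ball, deform a section to $(Q+\epsilon,dQ)$, where $Q$ is an indefinite nondegenerate quadratic form. Changing the sign of $\epsilon$ near the centre is a path of solutions, and it changes the difference class by $\pm1$. Both signs are available, so the slabs can be joined.

For $\mathcal Z$, join the two functions by a generic path. It leaves the space of solutions only at finitely many births and deaths of small spheres. The zero set always has another component, since it meets the sides of the slab. Join the small sphere to another component by an arc whose interior misses the zero set, and apply (1). The resulting surface is isotopic to the one without the sphere. Thus each birth or death can be replaced by a path of nodal functions. ∎

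*Proof of Proposition 4.1.* After shrinking and rescaling, take $K_0$ to be the box $[0,6]\times[-2,2]^2$. For $0<a\le5$ put
$$E_a=\overline{N\setminus K}\ \cup\ ([0,a]\times D).$$
Let $S(E_a)$ be the space of solutions on $E_a$ that are standard along the boundary, except on the face $\{a\}\times D$. Let $S_c(E_a)$ be the subspace with end $c$ on that face. Write $o$ for the standard end.

Isotopies in the $x$-direction preserve $z$, so $S_o(E_1)$ is equivalent to our original solution space.

*Gluing on any slab is a weak equivalence $S_c(E_a)\to S_{c'}(E_b)$, for $b<5$.* First suppose $c'=c$. A compact family in $S_c(E_a)$ can be deformed so that all its members agree on $[a-\epsilon,a]\times D$. Compare the gluing map with the homeomorphism that stretches $[a-\epsilon,a]$ over $[a-\epsilon,b]$ and is a translation near both endpoints. On this family, the two maps differ by the choice of one fixed slab with given ends. By Lemma 4.2 they are homotopic on the family, so gluing is a weak equivalence.

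For general $c'$, Lemma 4.2 supplies further slabs from $c'$ to $c$ and from $c$ to $c'$. The two-out-of-six property proves the assertion.

Now let $\mathcal B$ be the space of slabs on $[1,2]\times D$, and let
$$r:S(E_2)\to\mathcal B$$
be restriction. It is a microfibration, because the relation is open and there is a continuous linear extension operator in the $x$-direction.

Fix $b_0\in\mathcal B$. Choose $e\in\mathcal B$ with the same left end as $b_0$ and with right end $o$. Let $\chi(x)$ equal $1$ near $x=1$ and $0$ near $x=2$. For $b$ in a neighbourhood $U$ of $b_0$, the section $e+\chi(b-b_0)$ is a slab. Substituting it for $b$ gives a map over $U$,
$$r^{-1}(U)\longrightarrow U\times S_o(E_2).$$
On each fibre this is a gluing map. By (Q2), it is a weak equivalence over every open subset of $U$. The Dold–Thom criterion shows that $r$ is a quasifibration.

By (Q1), both $S(E_2)$ and $\mathcal B$ are equivalent to their formal analogues, since their domains are connected and have a free face. Formal restriction is a fibration. Comparing fibres over the standard slab gives the h-principle for $S_o(E_1)$. ∎

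## 5. Making a family Heegaard

**Proposition 5.1.** *Let $m$ be flat and $(P,P_0)$ a finite polyhedral pair. Let $p\mapsto f_p$ be a map $(P,P_0)\to(\mathcal Z(m),\mathcal H(m))$, with genus at least two over $P_0$. After shrinking the marking, this map is homotopic relative to $P_0$ to a map into $\mathcal Z^H(m)$.*

### 5.1. Drilling gradient lines

A function $h$ and a Riemannian metric are *admissible* on a region $R$ if, at each critical point of $h$ in $R$, the Hessian has positive trace on every 2-plane. Such a Hessian has at least two positive eigenvalues and positive trace.

Put $v=\nabla h$. A *height* for $v$ is a function $h'$ that equals $h$ near the zeros of $v$ and satisfies $dh'(v)>0$ elsewhere.

A *peak* of $h'$ is a smooth point of $\partial R$ at which

- $h'|_{\partial R}$ is critical, with negative semidefinite Hessian, and
- the inward derivative of $h'$ is nonnegative.

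This is a closed condition on 2-jets. Admissibility implies that $v\ne0$ at a peak, so $v$ points strictly inward there.

A *flow arc* is a compact trajectory segment of $v$, with interior in $\operatorname{int}R$, which meets the smooth part of $\partial R$ transversely at both ends. Distinct flow arcs are disjoint.

**Lemma 5.2.** *Let $R$ be a compact oriented smooth 3-manifold with an admissible pair, and let $T$ be a finite set of flow arcs. Suppose there is a height all of whose peaks are nondegenerate on $\partial R$ and are initial points of arcs in $T$. Then removing an open tubular neighbourhood of $T$ from $R$ leaves a disjoint union of handlebodies.*

*Proof.* Call the height $h'$. After a small perturbation, the initial points that are not peaks are regular points of $h'|_{\partial R}$. Near each initial point choose coordinates $y\in\mathbb R^2$ on $\partial R$ in which $h'$ is, up to a constant, either $-|y|^2$ or $y_1$. Extend $y$ constantly along trajectories. For small $\rho$, this gives disjoint flow boxes $\{|y|\le\rho\}$ around the arcs.

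Choose a smooth function $\psi$ on $(0,\infty)$ which vanishes on $[\rho,\infty)$, has $\psi'<0<\psi''$ on $(0,\rho)$, and tends to $+\infty$ at $0$. Adding $\psi(|y|)$ to $h'$ in each box gives a proper function $h''$ on $R\setminus T$, bounded below. Since $dh''(v)=dh'(v)$, there are no new interior critical points.

The function $h''$ has no peaks:

- On the final disc of a box, $v$ points outward.
- On an initial disc of the first kind, $-|y|^2+\psi(|y|)$ has no critical points.
- On an initial disc of the second kind, $y_1+\psi(|y|)$ has positive radial second derivative at every critical point.

Perturb $h''$ to a Morse function on a manifold with boundary. Its interior critical points have index at most one. So do its boundary critical points with inward gradient. The other boundary critical points do not change the homotopy type of sublevel sets. Hence $R\setminus T$ is homotopy equivalent to a graph, and (Q8) applies. ∎

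The hypothesis of Lemma 5.2 is preserved when $T$ is enlarged. This will allow different local choices of arcs to be used simultaneously.

### 5.2. Choosing the vector fields

**Lemma 5.3.** *On a compact connected 3-manifold with nonempty boundary, the space of admissible pairs is weakly contractible.*

*Proof.* Admissibility is an open invariant relation, so (Q1) applies. For a fixed metric, the formal condition is that $dh\ne0$ or the Hessian lies in a certain convex cone. Adding positive multiples of the metric to the Hessian preserves this condition and moves any compact set into the cone. So the fibres of the relation are weakly contractible. ∎

**Lemma 5.4.** *Every bundle of oriented handlebodies of genus $g\ge2$ over a finite complex has a fibrewise admissible pair whose gradient points strictly outward along the boundary.*

*Proof.* By (Q7), the bundle is determined by its monodromy in the handlebody group. By (Q6), the associated bundle with fibre $\mathcal T_\varepsilon$ has a section. Schottky uniformisation then gives a continuous family $Y_p=\mathbb H^3/\Gamma_p$ with that monodromy.

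Choose $g$ short meridians with connected complement. Their collars lift to disjoint annuli in the Riemann sphere, whose moduli tend to infinity as $\varepsilon\to0$. An annulus of large modulus contains an essential round annulus of the same modulus up to a universal additive constant. Choose these round annuli equivariantly.

Each round annulus spans the region between two planes in $\mathbb H^3$. These regions are disjoint and are arranged as the edges of the Cayley tree of $\Gamma_p$. Their widths are at least $L$, where $L\to\infty$ as $\varepsilon\to0$. Thus
$$d(o,\gamma o)\ge L|\gamma|-\mathrm{const},$$
where $|\gamma|$ is word length. After slightly decreasing $L$, this holds locally uniformly in $p$. Take $\varepsilon$ so small that $(2g-1)e^{-L}<1$. Then the Poincaré series
$$h_o(x)=-\sum_{\gamma\in\Gamma_p}\frac1{\cosh d(x,\gamma o)}$$
converges with all derivatives. It defines a negative function on $Y_p$ tending to zero at infinity.

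Write $\mathbf g$ for the hyperbolic metric and $c=\cosh d(\,\cdot\,,o)$. Then $\operatorname{Hess}c=c\,\mathbf g$, so
$$\operatorname{Hess}(-1/c)=c^{-1}(\mathbf g-2\theta\otimes\theta),\qquad \theta=dc/c,\quad|\theta|<1.$$
This has positive trace on every 2-plane. Hence so does $\operatorname{Hess}h_o$.

Choose base points locally in $p$, and combine the functions $h_o$ by a partition of unity on the parameter space. The resulting functions $h_p$ retain these properties. Take a compact convex neighbourhood of the convex core that contains the chosen base points. Along its outward normal rays, every summand has positive derivative.

For small $\eta>0$, the sets $\{h_p\le-\eta\}$ are therefore compact cores with product complements, and $\nabla h_p$ points outward along their boundaries. They form a handlebody bundle with the given monodromy, which is isomorphic to the given bundle. ∎

Return to Proposition 5.1 and put $R_p^\pm=\{\pm f_p\ge0\}$. Attach a cylinder $P_0\times[0,1]$ to $P$, extend the family constantly along it, and use its free end as the new $P_0$.

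For each sign, choose a family of functions and metrics on $N$ as follows.

- Over the old $P$, use a fixed Morse function whose critical points all lie in $K_0\cap\{\pm z<0\}$. It has no critical points in any $R^\pm_p$.
- Over the new $P_0$, use Lemma 5.4 on $R_p^\pm$, extended arbitrarily to $N$.
- Over the cylinder, interpolate by Lemma 5.3. Extensions to $N$ form a convex set and cause no obstruction.

The resulting pairs are admissible on $R_p^\pm$. Their gradients $v_p^\pm$ do not vanish at nodes. Over $P_0$ they point outward, so there are no flow arcs there.

### 5.3. Local choices of arcs

A *system* at $p$ is a finite set of pairwise disjoint flow arcs of $v_p^+$ in $R_p^+$ and of $v_p^-$ in $R_p^-$, avoiding the centres of the marked balls.

Call a system *sufficient* if the following holds for each sign. For every finite set of flow arcs of that sign containing those of the system, and every small enough resolution $f'$ of $f_p$, drilling those arcs from $\{\pm f'\ge0\}$ leaves a disjoint union of handlebodies.

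**Lemma 5.5.** *Every $p_0$ has a system such that all nearby systems, at all nearby parameters, are sufficient.*

*Proof.* Fix a sign and write $f,R,h,v$ for the data at $p_0$.

*Step 1: there is a height with no peaks near the nodes.* At a node $x$, choose a covector $\eta$ such that $\eta(v_x)>0$ and $\operatorname{Hess}f|_{\ker\eta}$ is nondegenerate and indefinite. This is possible because the second condition is open, nonempty and invariant under $\eta\mapsto-\eta$.

In a chart centred at $x$, let $\ell$ be the linear function with differential $\eta-dh_x$. Take a cut-off $\chi$, equal to $1$ near $x$, with small support and with $|d\chi|\cdot\mathrm{dist}(\cdot,x)$ uniformly small. Then $d(h+\chi\ell)(v)$ is close to
$$(1-\chi)\,dh_x(v_x)+\chi\,\eta(v_x)>0.$$
Doing this at every node gives a height $\hat h$.

Let $(f',h')$ be $C^2$-close to $(f,\hat h)$. Consider a regular zero of $f'$ near $x$ at which the restriction of $h'$ to the zero set is critical. There $df'=\mu\,dh'$, with $\mu$ small and nonzero. The Hessian of the restriction is
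$$-\mu^{-1}\bigl(\operatorname{Hess}f'-\mu\operatorname{Hess}h'\bigr)\big|_{\ker dh'},$$
which is indefinite. So a fixed neighbourhood of the nodes contains no peaks for any such $(f',h')$.

The peaks of $\hat h$ now form a compact set in the smooth part of $\partial R$. After perturbing $\hat h$ near that set, they are nondegenerate and finite in number.

*Step 2: almost every point near a peak begins a flow arc.* Let $D'\subset\partial R$ be a small disc around the peak, on which $v$ points inward.

A forward orbit that stays in $R$ accumulates only at zeros of $v$ in $R$. On some neighbourhood $O$ of those zeros, admissibility gives $\operatorname{div}v\ge c>0$. The set of points whose orbits stay in $O$ after a given time has volume zero, since otherwise its volume would grow without bound under the flow. Hence almost every orbit starting in $D'$ returns to $\partial R$.

The flow map $D'\times(0,\infty)\to N$ is a local diffeomorphism. Apply Sard's theorem to the projection to $D'$ from the preimage of the smooth part of $\partial R$. It shows that almost every orbit meets that part transversely. Only countably many of the orbits meet any given point. This proves the step.

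*Step 3.* For both signs, choose a flow arc starting very close to each peak. By Step 2 we can make all endpoints distinct and avoid the marked centres. This gives a system.

For $p$ near $p_0$, the function $h_p+\hat h-h$ is a height for $v_p$. On a small resolution of $f_p$, it has exactly one peak near each old peak and no others, by Step 1 and nondegeneracy. Compose it with a small diffeomorphism, supported near the peaks and preserving the surface, that moves the peaks to the initial points of the given nearby system. Lemma 5.2 now applies to every larger set of flow arcs. ∎

### 5.4. Proof of Proposition 5.1

Flow arcs persist under small changes of the parameter and the initial point. So $P$ is covered by the interiors of finitely many compact sets $U_j$, each carrying a continuous family of systems as in Lemma 5.5. We next make the choices disjoint on overlaps.

Let $n=\dim P$, let $s$ bound the number of arcs in these systems, and put $M=2^{n+2}s+1$. Slightly displacing initial points gives $M$ mutually disjoint families of sufficient systems over each $U_j$. Choose $\delta>0$ so that, at each point of $U_j$, endpoints from different ones of these families are more than $\delta$ apart.

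Triangulate $P$ so finely that the closed star of each simplex $\tau$ lies in some $U_{j(\tau)}$. Also require that endpoints move by less than $\delta/10$ over any star on which they are defined.

In order of increasing dimension, assign to $\tau$ one of the $M$ families over $U_{j(\tau)}$. The families already assigned to its faces have at most $2^{n+2}s$ endpoints in total. At the barycentre of $\tau$, each such endpoint is within $\delta/2$ of the endpoints of at most one candidate. Hence some candidate $T_\tau$ shares no endpoint with the earlier families anywhere on the star of $\tau$. Flow arcs with no common endpoint are disjoint, whatever their signs.

Choose functions $\lambda_\tau:P\to[0,1]$ with $\max_\tau\lambda_\tau=1$, supported in the open stars of the barycentres in the barycentric subdivision. Two supports meet only if one simplex is a face of the other. Since stars are contractible, the arcs have continuous families of neighbourhoods as in (1). By compactness, these can be taken disjoint wherever supports overlap, and disjoint from the marked balls after shrinking.

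At time $w\in[0,1]$, give the tubes along $T_\tau(p)$ weight $w\lambda_\tau(p)$. This is a homotopy in $\mathcal Z$, constant over $P_0$.

At time one, every resolution is isotopic to a small resolution of $f_p$ with tubes added along a set of arcs containing a sufficient system. Each side is obtained by drilling the arcs of its own sign, which leaves handlebodies, and attaching 1-handles along the arcs of the other sign. So both sides are disjoint unions of handlebodies. Since a handlebody has connected boundary and $N$ is connected, each side is a single handlebody. ∎

**Corollary 5.6.** *For a flat marking, the map $C_n(m)\to H_n(\mathcal Y(m),\mathcal Z^H(m))[t^{-1}]$ is zero.*

*Proof.* After multiplying by a power of $t$, a class is carried by a map $(P,P_0)\to(\mathcal F,\mathcal H)$ with genus at least two over $P_0$. Proposition 4.1 deforms it inside $\mathcal Y$, relative to $P_0$, into $\mathcal Z$. Proposition 5.1 deforms it further into $\mathcal Z^H$. ∎

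## 6. Moving handles

We use the following observation twice. For an augmented semi-simplicial or multi-semi-simplicial space $Y_\bullet\to Y$, let $F_pH_n(Y)$ be the image of the homology of the $p$-skeleton. Suppose two maps $\varphi,\psi$ of such augmented spaces agree on the homology of every unaugmented level. Then they agree on the relative homology of successive skeleta, so
$$(\varphi_*-\psi_*)F_p\subset F_{p-1}.\tag{2}$$
If $|Y_\bullet|\to Y$ is surjective on $H_n$, then $F_n=H_n(Y)$. Also $F_{-1}=0$.

For $f\in\mathcal H(m)$, put $\Sigma^\circ=f^{-1}(0)\setminus\operatorname{int}K$. This surface is connected. Indeed, capping its boundary circles gives the resolution in which all cones become two-sheeted, and that resolution is a Heegaard surface.

**Lemma 6.1.** *For any marking, a product of $n+1$ operators of the form $t_i-t$ is zero on $H_n(\mathcal H(m))[t^{-1}]$.*

*Proof.* For $1\le i\le k$, choose disjoint intervals $I_i\subset\partial\Sigma^\circ\cap\partial K_0$. Choose intervals $I_i'\subset\partial\Sigma^\circ\cap\partial K_i$, on the upper nappe if $K_i$ is conical.

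Let $Y_{p_1,\dots,p_k}$ be the following covering space of $\mathcal H(m)$. A point over $f$ is an isotopy class of systems of disjoint arcs in $\Sigma^\circ$ with connected complement. The system has $p_i+1$ arcs from $I_i$ to $I_i'$, ordered as in (Q4). Face maps delete arcs.

Suppose $\Sigma^\circ$ has genus $g$. Cutting along the first $k-1$ families lowers the genus by at most $\sum_{i<k}(p_i+1)$. By (Q4), forgetting the last family is therefore $(g-k-\sum_{i<k}p_i)$-connected in that multidegree, and so is $(g-k)$-connected on realisations. Iterating, $|Y_\bullet|\to\mathcal H(m)$ is $(g-k)$-connected over genus $g$. Thus every class in $H_n$ lies in $F_n$ after multiplication by a power of $t$.

Shrink all balls by half and extend the arcs radially. Represent $t$ by a handle in the shell of $K_0$, just to the left of the $i$th family. Represent $t_i$ by a handle in the shell of $K_i$, just to the left of the same family. Both operations lift to maps of the augmented objects.

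On each level, these two maps are homotopic on compact families. By (Q4) we can choose representatives of the arcs continuously. Make the handle very small and slide it along the left side of the leftmost arc of the $i$th family, framed by the tangent to that arc. It crosses no arc, because the same arc is leftmost at both ends.

By (2), every $t_i-t$ lowers the same filtration. The lemma follows. ∎

**Lemma 6.2.** *Let $m'$ be obtained from a marking $m$ by applying $s^\pm$ to a flat ball. Then $s^\pm:C_n(m)\to C_n(m')$ is surjective.*

*Proof.* By symmetry, suppose the new ball $K_i$ has model $x^2+y^2-z^2$. Define a local operation $u$ on the spaces for $m'$ by adding a thin tube of weight one along
$$\alpha=\{(0.6,\,0,\,z):|z|\le0.6\}$$
and shrinking $K_i$ by half.

The two nappes are now joined by two parallel necks, one of them pinched. Slide one foot of the pinched neck along the other neck. This turns it into a small trivial pinched handle on a one-sheeted hyperboloid. Hence $u$ preserves the Heegaard condition. Moreover, up to a diffeomorphism supported in $K_i$ and a homotopy of the inserted function, $u$ factors as follows: resolve the node to one sheet, mark a flat ball on that sheet, and apply $s^+$. So it suffices to show that $u$ is invertible on $C_n(m')$.

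By Lemma 3.1, $u$ is an equivalence on $\mathcal F$. On $H_*(\mathcal H(m'))[t^{-1}]$, the operators $t,t_i,u$ commute, and $t_i-t$ is nilpotent in each degree. We show that $u-t_i$ is also nilpotent in each degree. Then
$$u=t+(t_i-t)+(u-t_i)$$
is invertible, and the five lemma finishes the proof.

For $f\in\mathcal H(m')$, let $X=\{f\ge0\}\setminus\operatorname{int}K$, and let $A$ be the annulus $X\cap\partial K_i$. A *dual disc* is a properly embedded disc in $X$, radial near $A$, whose boundary consists of two arcs:

- an arc in $\Sigma^\circ$ with interior disjoint from $K$;
- a spanning arc of $A$ at a constant longitude in $(\pi/2,3\pi/2)$, called its *edge*.

*Dual discs exist.* The manifold $X$ is homeomorphic to the positive side of the resolution with all $a_j<0$. Attach 2-handles along any subset of the annuli belonging to balls with model $+(x^2+y^2-z^2)$. The result is the positive side of another resolution, so it is a handlebody. Now (Q5) gives a disc crossing $A$ once and missing the other annuli. The remaining components of $X\cap\partial K$ are discs and can be avoided by an isotopy.

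*The complex of disjoint dual discs is contractible.* Its vertices are actual discs, and we use the surgery argument of [McC, Cho]. Given a finite subcomplex, choose a dual disc $\Delta_*$ transverse to all its vertices and with a different edge.

Every intersection arc or circle cuts off a subdisc of $\Delta_*$ missing the edge. Choose such a subdisc $E$ minimal under inclusion, coming from a vertex $\Delta$. Surger $\Delta$ along $E$, keep the disc containing the edge, and push it off to obtain $\Delta'$.

The disc $\Delta'$ is disjoint from $\Delta$. By minimality of $E$, it is also disjoint from every vertex of the subcomplex that misses $\Delta$. Replacing $\Delta$ by $\Delta'$ is therefore a homotopy, and it reduces the number of intersection components with $\Delta_*$. Eventually the subcomplex lies in the star of $\Delta_*$.

*Conclusion.* Equip each dual disc with a small extension across $\Sigma^\circ$ into $\{f<0\}$. The surgery argument is unaffected. For a fixed extended disc, cutting out a dual disc transversely is an open condition on $f$. Disjointness of the resulting dual discs is also open.

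Let $Y_p$ consist of $f$ together with $p+1$ extended discs whose dual discs are disjoint, ordered by increasing longitude. Give the set of extended discs the discrete topology. By (Q3), $|Y_\bullet|\to\mathcal H(m')$ is a weak equivalence.

Place the handle of $t_i$ at longitude zero. Extending discs radially lifts both $u$ and $t_i$ to $Y_\bullet$. On each level, rotate $\alpha$ towards the first disc, and slide it across a parallel copy of that disc until it is a tiny arc on the upper nappe. Then rotate it back to longitude zero. This moves the tube without meeting any of the chosen dual discs. It can be done continuously over compact families, since the group of diffeomorphisms of a disc fixing a boundary arc is contractible.

So $u$ and $t_i$ agree on the homology of each level. By (2), $(u-t_i)^{n+1}=0$ on $H_n(\mathcal H(m'))$. ∎

## 7. Proof of Theorem 3.2

Assume inductively that $C_n(m)=0$ for all $n<d$ and all markings. This is vacuous for $d=0$. By Lemma 6.2, it suffices to prove $C_d(m)=0$ for flat $m$. Throughout this section, $t$ is inverted in all homology groups.

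### Step 1: the strata

Let $\mathcal Y_j\subset\mathcal Y(m)$ consist of the sections with exactly $j$ zeros. Define $\mathcal Y_{\le j}$, $\mathcal Z^H_j$ and $\mathcal Z^H_{\le j}$ similarly. The sets $\mathcal Y_{\le j}$ are open and exhaust $\mathcal Y$, and $(\mathcal Y_0,\mathcal Z_0^H)=(\mathcal F,\mathcal H)$.

Record the positions of the zeros and the forms $D\xi$ at them. This makes $\mathcal Y_j$ a fibre bundle over the space of $j$-point configurations in $N\setminus K$ labelled by $\mathcal G$. Local trivialisations come from diffeomorphisms of $N$ and automorphisms of $T^*N$. Restricting to symmetric labels does not change its weak homotopy type. Over symmetric labels, diffeomorphisms trivialise the pair $(\mathcal Y_j,\mathcal Z_j^H)$ locally.

The fibre pair is equivalent to $(\mathcal F(m'),\mathcal H(m'))$, where $m'$ has $j$ additional conical balls. Indeed, in a compact family we can interpolate to the quadratic model in sufficiently small balls around the zeros. Nondegeneracy ensures that this creates no other zeros.

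The Serre spectral sequence and the induction hypothesis now give two facts.

**(a)** $H_n(\mathcal Y_j,\mathcal Z^H_j)=0$ for $n<d$. This also holds with coefficients twisted by the sign of the permutation of the zeros.

**(b)** $H_d(\mathcal Y_1,\mathcal Z^H_1)$ is generated by the images of $C_d(m^+)$ and $C_d(m^-)$. Here $m^\pm$ has one additional conical ball of the indicated sign.

### Step 2: the Gysin sequences

Near a point of $\mathcal Y_j$, the form $\xi$ has a unique zero $x_i$ near each of the $j$ old zeros. The values $f(x_i)$ are normal coordinates to the stratum.

Choose bump functions $\beta_i$ depending continuously on the configuration. The map
$$\bigl((f,\xi),(a_i)\bigr)\longmapsto(f,\xi)+\sum a_i(\beta_i,d\beta_i)$$
is a local homeomorphism along the zero section, with inverse determined by those coordinates. Since the spaces are metrisable, it restricts to a tubular neighbourhood of $\mathcal Y_j$ in $\mathcal Y_{\le j}$. Its restriction over $\mathcal Z^H_j$ is a tubular neighbourhood in $\mathcal Z^H_{\le j}$.

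Excision and the Thom isomorphism give exact sequences, compatible with $t$,
$$H_{d+1-j}(\mathcal Y_j,\mathcal Z^H_j;\mathbb Z^{\rm sign})\to H_d(\mathcal Y_{\le j-1},\mathcal Z^H_{\le j-1})\to H_d(\mathcal Y_{\le j},\mathcal Z^H_{\le j}).$$
By (a), the second map is injective for $j\ge2$. Corollary 5.6 therefore forces it to be zero for $j=1$. Hence
$$\partial:H_d(\mathcal Y_1,\mathcal Z_1^H)\longrightarrow C_d(m)$$
is surjective. Up to sign, $\partial$ is the difference of the two resolutions of the node.

Let $m_r$ be $m$ with $r$ additional flat balls $K_{k+1},\dots,K_{k+r}$. By (b) and Lemma 6.2, the source of $\partial$ is generated by the images of $s^+$ and $s^-$ on $C_d(m_1)$. One resolution of the node made by $s^\pm$ restores the flat disc, and the other adds a trivial handle. Thus
$$\partial\circ s^\pm=\iota_{k+1}(1-t_{k+1})$$
up to sign, and we conclude that
$$C_d(m)=\iota_{k+1}(1-t_{k+1})\,C_d(m_1).\tag{3}$$

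### Step 3: nilpotence

Equation (3) holds for every flat marking. Applying it $d+1$ times gives
$$C_d(m)=\iota\prod_{a=1}^{d+1}(1-t_{k+a})\;C_d(m_{d+1}),\tag{4}$$
where $\iota$ forgets all the additional balls.

We claim that $\prod_{a=1}^{d+1}(t-t_{k+a})$ is zero on $C_d(m_{d+1})$. Consider the exact sequence
$$H_d(\mathcal F)\to C_d\to H_{d-1}(\mathcal H).$$
By Lemma 6.1, any $d$ of the factors annihilate the right-hand group. By Lemma 3.1, the remaining factor annihilates the left-hand group. This proves the claim.

Write $1-t_{k+a}=(1-t)+(t-t_{k+a})$ and expand (4). The result is
$$C_d(m)=(1-t)\,C_d(m).$$

The group $C_d(m)$ is the direct sum of its pieces indexed by $\pi_0\mathcal F(m)\cong\mathbb Z$, and $t$ is an automorphism shifting this grading by one. If $y\ne0$, its highest and lowest components show that $(1-t)y$ has nonzero components in at least two degrees. So no nonzero homogeneous element lies in the image of $1-t$. Therefore $C_d(m)=0$.

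This completes the induction and proves Theorem 3.2 and Theorem A. ∎

## 8. The corollaries

*Proof of Corollary B.* By Waldhausen's uniqueness theorem for Heegaard splittings of $S^3$ [Wd], the group $\mathrm{Diff}_\partial(D^3)$ acts transitively on $\mathcal H_g(S^3)$. By (Q7), this group is contractible and the stabiliser of a surface has contractible components. Hence $\mathcal H_g(S^3)\simeq BG_g$, compatibly with stabilisation. Theorem A gives the isomorphism.

The space $\Omega_0^3S^3$ is a connected loop space with finite homotopy groups $\pi_{n+3}(S^3)$, so its positive-degree homology groups are finite. Serre's theorem that the first $p$-torsion in $\pi_*(S^3)$ is a $\mathbb Z/p$ in degree $2p$ gives the statement about $p$-torsion.

Finally, $\pi_1=\pi_2=\mathbb Z/2$. The first Postnikov invariant of a loop space is primitive, and $H^3(K(\mathbb Z/2,1);\mathbb Z/2)$ has no nonzero primitive element. So that invariant vanishes, and $H_1=H_2=\mathbb Z/2$. ∎

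*Proof of Corollary C.* Rationally, $S^3$ is $K(\mathbb Q,3)$. So $\mathrm{Map}^0_*(N,S^3)$ is rationally
$$K(H^2(N;\mathbb Q),1)\times K(H^1(N;\mathbb Q),2).$$
With $b=b_1(N)$, its Poincaré series is $(1+x)^b(1-x^2)^{-b}=(1-x)^{-b}$. ∎
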